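# Grothendieck's theorem does not imply cotype 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Banach space of type 2 that fails cotype 2, although every 2-summing operator on it is 1-summing and every operator from a $C(\Omega)$-space into it is 2-summing. It embeds in a space $Z$ such that both $Z$ and $Z^*$ satisfy Grothendieck's theorem. We also show that the cotype 2 constants of $n$-dimensional subspaces of such spaces are $O(\sqrt{\log\log n})$, and that this is sharp. For weak Hilbert spaces we bound the distance of $n$-dimensional subspaces to Euclidean space by $O(\log\log n)$, and show that the exponent of $\log\log n$ cannot be lowered.

## 1. Introduction

All spaces are real, and $\Pi_p$ denotes the $p$-summing operators. By theorems of Maurey [Ma], following Dubinsky, Pełczyński and Rosenthal [DPR], a space $X$ of cotype 2 has these properties:

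- **(M1)** Every operator from a $C(\Omega)$-space into $X$ is 2-summing.
- **(M2)** $\Pi_1(X,Y)=\Pi_2(X,Y)$ for all $Y$.
- **(M3)** $\Pi_q(Y,X)=\Pi_2(Y,X)$ for all $Y$ and all $2\le q<\infty$.

Galicer, Lassalle and Turco [GLT, Corollary 3.16] use these theorems to show that ideals of $p$-compact operators coincide under cotype 2 hypotheses, and they prove that their ranges of exponents are sharp. Whether the cotype hypothesis is itself necessary comes down to the first of two classical problems (see [P2, Chapter 6] and [DJT, Chapter 11] for background).

1. Does (M1), or the equivalent property (M2), imply cotype 2?
2. Does every *GT space* have cotype 2? Here $X$ is a GT space if every operator $X\to\ell_2$ is 1-summing.

**Previous results.** Both answers are positive for Banach lattices, and more generally for spaces with the Gordon–Lewis property [P2, Chapter 8]. In general, both hypotheses imply the *Orlicz property*
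$$\Big(\sum\|x_k\|^2\Big)^{1/2}\le C\max_\pm\Big\|\sum\pm x_k\Big\|,$$
and hence weak cotype 2 [Ju]. Talagrand [T1, T3] showed that the Orlicz property does not imply cotype 2. His examples are lattices, so they fail (M1). To my knowledge, both problems have remained open. We answer both negatively.

**Theorem A.** *There is a Banach space $X$, an $\ell_2$-sum of finite-dimensional spaces, that has type 2 and satisfies (M1), (M2) and (M3), but does not have cotype 2.*

Thus Kwapień's characterization of Hilbert space [Kw] fails if cotype 2 is weakened to (M1)–(M3). Since $X$ is reflexive and has the approximation property, [GLT, Theorems 3.11 and 3.13] give
$$\mathcal K_1(E;X^*)=\mathcal K_2(E;X^*),\qquad \mathcal K_2(X^*;E)=\mathcal K_q(X^*;E)$$
for all $E$ and $2\le q<\infty$, where $\mathcal K_p$ denotes the $p$-compact operators. So neither cotype 2 statement in [GLT, Corollary 3.16] has a converse.

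**Theorem B.** *There is a separable Banach space $Z$ such that $Z$ and $Z^*$ are GT spaces and $Z$ does not have cotype 2.*

We also determine how badly cotype 2 can fail. Let $c_n(X)$ be the supremum of the Gaussian cotype 2 constants of subspaces of $X$ of dimension at most $n$. Let $d_n(X)$ be the supremum of their Banach–Mazur distances to Euclidean space.

The best general bounds I know are $c_n=O(\log n)$ under weak cotype 2, and $d_n=O(\log n)$ for weak Hilbert spaces [P3, P4]. For weak Hilbert spaces with an unconditional basis, $d_n$ grows more slowly than every iterated logarithm [NT].

**Theorem C.** *The following estimates hold for all $n\ge16$.*

1. *If $X$ has weak cotype 2, then $c_n(X)\le C_X\sqrt{\log\log n}$. The space in Theorem B can be chosen with $c_n(Z)\ge c\sqrt{\log\log n}$.*
2. *If $X$ is a weak Hilbert space, then $d_n(X)\le C_X\log\log n$. For each $\epsilon>0$ there is a weak Hilbert space $W$ with $d_n(W)\ge c_\epsilon(\log\log n)^{1-\epsilon}$.*

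Johnson and Naor [JN, §4] ask whether every weak Hilbert space is log-Hilbertian. They prove that log-Hilbertian spaces satisfy the Johnson–Lindenstrauss lemma, and that this forces $d_n\le 2^{2^{O(\log^*n)}}$. Theorem C therefore answers their question negatively.

**The idea.** We use $L$ Euclidean spaces, called levels, of widely separated dimensions. Each carries $N$ random unit vectors, and the norm couples vectors with the same index across levels. A finite family of functionals assigns a weight to each index.

At a given level, the indices of large weight are controlled by cotype 2 of an auxiliary space. The indices of small weight are controlled by a non-Gaussian random vector adapted to the family. Each index has intermediate weight at no more than one level, which makes the estimates independent of $L$.

Widely separated scales also appear in Talagrand's examples. Section 5 adapts Pisier's embedding method [P1].

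## 2. Cotype with respect to an adapted random vector

We write $|\cdot|$ for Euclidean norms, $\|\cdot\|_{HS}$ and $\|\cdot\|_{S_1}$ for the Hilbert–Schmidt and trace norms, and $a_k$ for approximation numbers. Let $g$ be a standard Gaussian vector and $\varepsilon$ a vector of independent random signs. We freely use Pietsch domination and the Khintchine–Kahane inequalities [DJT].

For $u:\ell_2^m\to X$ put
$$\sigma(u)=\Big(\sum_k\|ue_k\|^2\Big)^{1/2},\qquad \ell(u)=(\mathbb E\|ug\|^2)^{1/2}.$$
The Gaussian cotype 2 and type 2 constants $C_2(X)$ and $T_2(X)$ are the best constants in $\sigma\le C_2\ell$ and $\ell\le T_2\sigma$. They are finite exactly when their Rademacher versions are.

A *$q$-vector* is a symmetric random vector $\varphi\in\mathbb R^m$ such that $\|\langle\varphi,t\rangle\|_{L_q}\le|t|$ for all $t$. Put
$$\rho_q(u)=\sup\{\mathbb E\|u\varphi\|:\varphi\text{ is a $q$-vector}\}.$$
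Say that $X$ has **property $(P_q)$** if $\sigma(u)\le C\rho_q(u)$ for all $m$ and $u$.

Since $g/\sqrt q$ is a $q$-vector, we always have $\ell(u)\le C\sqrt q\,\rho_q(u)$. In particular, cotype 2 implies $(P_q)$.

**Lemma 1.** *For $2<q<\infty$, property $(P_q)$ implies $\Pi_q(Y,X)=\Pi_2(Y,X)$ for all $Y$. Property $(P_4)$ implies (M1) and (M2).*

*Proof.* This is Maurey's extrapolation argument. For $A:Y\to X$ and $u:\ell_2^m\to Y$, Pietsch domination gives $\rho_q(Au)\le\pi_q(A)\|u\|$. Hence $\pi_2(A)\le C\pi_q(A)$.

Now let $q=4$ and $A:\ell_\infty^m\to X$. Choose a probability vector $p$ with $\|Af\|\le\pi_2(A)\|f\|_{L_2(p)}$. If $\|f\|_{L_4(p)}=1$, splitting $f$ at height $t$ gives $\|Af\|\le t\|A\|+\pi_2(A)/t$. Thus
$$\pi_4(A)\le2(\|A\|\pi_2(A))^{1/2},\qquad\text{and so}\qquad \pi_2(A)\le4C^2\|A\|.$$
This gives (M1), because $C(\Omega)$ is an $\mathcal L_\infty$-space.

Finally, $Ae_k=\sqrt{p_k}\,x_k$, where $(x_k)$ has weak $\ell_2$-norm at most $\pi_2(A)$. Therefore $\sum\|vAe_k\|\le4C^2\pi_2(v)\|A\|$ for every 2-summing $v$ on $X$. This is (M2). ∎

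## 3. The construction

### Random vectors

Put
$$s_l=2^{17^l},\qquad n_l=s_l^8,\qquad H_l=\mathbb R^{n_l}.$$
Let $L$ range over all sufficiently large powers of 2, and set
$$I_L=\{L,\dots,2L-1\},\qquad H^L=\bigoplus_{l\in I_L}H_l,\qquad D=\dim H^L,\qquad N=D^{2L+1}.$$
Then $D\le s_{2L}$ and $\log(2N)\le s_L^{1/2}$. Fix diagonal orthogonal matrices $O_l$ on $H_l$ with trace zero. They are needed only in Section 7.

For sign vectors $\theta_i=(\theta_{l,i})_{l\in I_L}\in\{-1,1\}^D$, $i\le N$, write $\gamma_{l,i}=n_l^{-1/2}\theta_{l,i}$.

**Lemma 2.** *The $\theta_i$ can be chosen so that the following hold for every $l\in I_L$.*

*(a) $|\langle\gamma_{l,i},\gamma_{l,j}\rangle|\le s_l^{-2}$ for $i\ne j$, and $|\langle O_l\gamma_{l,i},\gamma_{l,j}\rangle|\le s_l^{-2}$ for all $i,j$.*

*(b) For every orthogonal projection $P$ on $H_l$ there is $J\subset[N]$ with $|J|\le2n_l^2$ such that*
$$\Big|\langle P\gamma_{l,i},\gamma_{l,j}\rangle-\delta_{ij}\frac{\operatorname{rank}P}{n_l}\Big|\le s_l^{-2}\qquad(i,j\notin J).$$

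*(c) The matrix $\Sigma_L=N^{-1}\sum_i\theta_i\otimes\theta_i$ satisfies $\Sigma_L\ge\frac12\mathrm{Id}$. Moreover, $N^{-1}\sum_i\langle\theta_i,t\rangle^q\le2q^{q/2}|t|^q$ for all $t$ and all even $q$ with $2\le q\le2L$.*

*Proof.* Choose all signs independently. We show that the total probability of failure tends to zero as $L\to\infty$. We drop the index $l$.

(a) We have $\langle O\gamma_i,\gamma_i\rangle=0$. By Hoeffding's inequality, each remaining condition fails with probability at most $2e^{-s^4/2}$. A union bound suffices.

(b) Take an $s^{-2}/4$-net of the symmetric contractions in operator norm, of size at most $(9s^2)^{n^2}$. For $A$ in the net, call $\{i,j\}$ *bad* (allowing $i=j$) if
$$|\langle A\gamma_i,\gamma_j\rangle-\delta_{ij}\operatorname{tr}A/n|>s^{-2}/2.$$
This has probability at most $2e^{-cs^4}$, by Hoeffding's inequality when $i\ne j$ and the Hanson–Wright inequality [RV] when $i=j$.

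Disjoint sets give independent events. So the probability that some $A$ in the net has $n^2$ disjoint bad sets is at most
$$(18s^2N^2e^{-cs^4})^{n^2}.$$
The sum of these bounds over $l\in I_L$ tends to zero. Outside this event, approximate $P$ by a net point $A$, and let $J$ be the union of a maximal disjoint family of bad sets for $A$.

(c) The tensor $N^{-1}\sum_i\theta_i^{\otimes q}-\mathbb E\theta_1^{\otimes q}$ has expected squared Euclidean norm at most $D^q/N\le1/D$. With probability at least $1-4L/D$, its norm is at most $1/2$ for every relevant $q$. Pair it with $t^{\otimes q}$ and apply Khintchine's inequality. ∎

Fix such a choice, and put $\Gamma_lz=\sum_i z(i)\gamma_{l,i}$. By (a), the Gram matrix of any $s_l^2$ of the $\gamma_{l,i}$ has norm at most 2. Thus, whenever $|B|\le s_l^2$,
$$|\Gamma_l(z1_B)|^2\le2|z1_B|^2,\qquad \sum_{i\in B}\langle x,\gamma_{l,i}\rangle^2\le2|x|^2. \tag{1}$$

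### The norm

We use a space $U$ with a normalized basis $(f_l)$ whose tail projections have norm at most $K$. Put $\lambda(L)=\|\sum_{l\in I_L}f_l\|$. We need two choices.

- $U=\ell_1$ with its usual basis. Then $\lambda(L)=L$.
- For $0<a<1/2$, $U$ is the real Hilbert space spanned in $L_2(-\pi,\pi)$ by the normalizations $f_l$ of $e^{\mathrm ilt}|t|^{-a}$. These form a basic sequence by Babenko's theorem [Ba]. Since $|\sum_{l\in I_L}e^{\mathrm ilt}|\ge L/2$ for $|t|\le1/L$, we have $\lambda(L)\ge c_aL^{1/2+a}$.

In both cases $\ell_2(U)$ has cotype 2. Constants below may depend on $U$ and its basis, but never on $L$.

For a family $A=(A_l)_{l\in I_L}$ of subsets of $[N]$, define $T_A:H^L\to\ell_2^N(U)$ by
$$T_Ax=\Big(\sum_{l:\ i\in A_l}\langle x_l,\gamma_{l,i}\rangle f_l\Big)_{i\le N}.$$
Call $A$ a *chain* if the sets $A_l$ increase with $l$ and $|A_l|\le s_l$. Let $X_L$ be $H^L$ with the norm
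$$\|x\|=\max\Big\{|x|,\ \max_{A\text{ a chain}}\|T_Ax\|\Big\},$$
and put $X(U)=(\bigoplus_LX_L)_{\ell_2}$.

Three estimates follow from the definition. For a chain $A$, each set $\{l:i\in A_l\}$ is a final segment of $I_L$. Hence
$$\|T_{A\cap B}x\|\le K\|T_Bx\|\quad\text{for chains }A,B. \tag{2}$$
For any family with $|A_l|\le s_l$, the triangle inequality gives
$$\|T_Ax\|\le\sum_l\sqrt{s_l}\max_{i\in A_l}|\langle x_l,\gamma_{l,i}\rangle|. \tag{3}$$
The constant chain $A_l=\{i\}$ gives
$$\Big\|\sum_l\langle x_l,\gamma_{l,i}\rangle f_l\Big\|_U\le\|x\|. \tag{4}$$

We shall also use that $\mathbb E\max_{i\le N}|G_i|\le\sqrt{2v\log(2N)}$ for centered Gaussian variables $G_i$ of variance at most $v$.

**Proposition 3.** $C_2(X_L)\ge c\lambda(L)/\sqrt L$.

*Proof.* Put $ue_i=N^{-1/2}(\gamma_{l,i})_l$ for $i\le N$, and let $G=ug$. By (4), $\sigma(u)\ge\lambda(L)$.

We have $\mathbb E|G|^2=L$. Each $\langle G_l,\gamma_{l,i}\rangle$ has variance at most $N^{-1}+s_l^{-4}\le2s_l^{-4}$. By (3),
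$$\mathbb E\|G\|\le\sqrt L+2\sum_ls_l^{-5/4}\le\sqrt L+1.$$
Hence $\ell(u)\le C\sqrt L$. ∎

**Proposition 4.** *If $U$ is a Hilbert space, then $X(U)$ has type 2.*

*Proof.* It suffices to bound $T_2(X_L)$ uniformly. Let $u:\ell_2^m\to X_L$ have $\sigma(u)=1$, and put $G=ug$. Then $\mathbb E|G|^2\le1$. Set
$$B_l=\{i:\mathbb E\langle G_l,\gamma_{l,i}\rangle^2>2s_l^{-2}\}.$$
By (1), $B_l$ cannot contain $s_l^2$ elements. Hence the sets $B'_l=\bigcup_{L\le j<l}B_j$ form a chain.

Given a chain $A$, split $A_l$ into its parts in $B'_l$, in $B_l\setminus B'_l$, and outside $B_l\cup B'_l$. Each $i$ belongs to $B_l\setminus B'_l$ for at most one $l$. Applying (2), (1) and (3), respectively, to the three parts gives
$$\|T_AG\|\le K\|T_{B'}G\|+\sqrt2|G|+\sum_l\sqrt{s_l}\max_{i\notin B_l}|\langle G_l,\gamma_{l,i}\rangle|.$$
The right side does not depend on $A$. Since $U$ is Hilbert, $\mathbb E\|T_{B'}G\|^2=\sigma(T_{B'}u)^2\le1$. The last term has expectation at most $2\sum_l s_l^{-1/4}\le1$. Thus $\mathbb E\|G\|\le K+3$. ∎

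## 4. The summing properties

The next lemma is the main step. We identify $X_L^*$ with $H^L$ through the inner product. Its unit ball is the convex hull of the Euclidean ball and
$$\mathcal T_L=\{T_A^*w:A\text{ a chain},\ \|w\|_{\ell_2^N(U^*)}\le1\}.$$

**Lemma 5.** *Every $F:\ell_2^m\to X_L^*$ with $\sigma(F)\le1$ can be written as*
$$F=T_B^*F_0+R+\big(\mu_ln_l^{-1/2}V_l\big)_{l\in I_L},$$
*where:*

- *$B$ is a chain and $F_0:\ell_2^m\to\ell_2^N(U^*)$ has $\sigma(F_0)\le K$;*
- *$R:\ell_2^m\to H^L$ has $\|R\|_{HS}\le3$;*
- *each $V_l:\ell_2^m\to H_l$ has $\|V_l\|\le2$;*
- *$\mu_l=|vf_l|\le1$ for some $v:U\to\ell_2$ with $\pi_2(v)\le1$.*

*Proof.* **Reduction.** Write $Fe_k=\sum_rp_{kr}y_{kr}$ as a finite convex combination. Here each $y_{kr}$ is $\|Fe_k\|$ times an element of the Euclidean ball or of $\mathcal T_L$.

Then $F$ is the isometry $e_k\mapsto\sum_r\sqrt{p_{kr}}e_{kr}$ followed by the operator $e_{kr}\mapsto\sqrt{p_{kr}}y_{kr}$. Composition with this isometry increases none of the norms in the statement; for $\sigma$ this follows from Cauchy–Schwarz. So it suffices to decompose the second operator.

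Its Euclidean columns have total Hilbert–Schmidt norm at most 1, and we put them in $R$. After relabelling, it remains to treat
$$Fe_k=T_{A^k}^*w^k,\qquad \sum_{k,i}\|w_i^k\|^2\le1,$$
where the $A^k$ are chains.

Define
$$\beta_i=\sum_k\|w_i^k\|^2,\qquad vy=(w_i^k(y))_{k,i},\qquad \mu_l=|vf_l|.$$
Then $\sum\beta_i\le1$ and $\pi_2(v)\le1$. The $H_l$-component of $Fe_k$ is $\Gamma_lz_{k,l}$, where $z_{k,l}(i)=w_i^k(f_l)1_{A_l^k}(i)$. These vectors satisfy
$$|\operatorname{supp}z_{k,l}|\le s_l,\qquad \sum_kz_{k,l}(i)^2\le\beta_i,\qquad \sum_k|z_{k,l}|^2\le\mu_l^2. \tag{5}$$
We split the coefficients $z_{k,l}(i)$ into three classes.

**Large weights: $\beta_i\ge1/s_l$.** The sets $B_l=\{i:\beta_i\ge1/s_l\}$ form a chain. This part of $Fe_k$ is
$$T_{A^k\cap B}^*w^k=T_B^*\widetilde w^k,$$
where each $\widetilde w_i^k$ is either zero or $w_i^k$ composed with a tail projection. Put $F_0e_k=\widetilde w^k$. Then $\sigma(F_0)\le K$.

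**Intermediate weights: $1/s_{l+1}\le\beta_i<1/s_l$.** Each $i$ satisfies this for at most one $l$. By (1) and (5), this part has squared Hilbert–Schmidt norm at most $2\sum\beta_i\le2$. Put it in $R$.

**Small weights: $\beta_i<1/s_{l+1}$.** Fix $l$, and write $s,n,\mu$ for $s_l,n_l,\mu_l$. Let $F_l:\ell_2^m\to H_l$ be this part. Let $P$ be the spectral projection of $F_lF_l^*$ for the interval $(4\mu^2/n,\infty)$, and let $r=\operatorname{rank}P$. Then
$$\|PF_l\|_{HS}\ge2\mu\sqrt{r/n}. \tag{6}$$

Take the set $J$ given by Lemma 2(b) for $P$. By (1) and (5), the part of $F_l$ with $i\in J$ has squared Hilbert–Schmidt norm at most $2|J|/s_{l+1}\le4/s$.

If $z$ vanishes on $J$ and has at most $s$ nonzero coordinates, then
$$|P\Gamma_lz|^2\le\frac rn|z|^2+s^{-2}\Big(\sum_i|z(i)|\Big)^2\le\Big(\frac rn+\frac1s\Big)|z|^2.$$
Summing over $k$ and using (5), we obtain
$$\|PF_l\|_{HS}\le\mu\sqrt{r/n}+3/\sqrt s.$$
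Together with (6), this gives $\|PF_l\|_{HS}\le6/\sqrt s$. Put $PF_l$ in $R$. The remainder $(\mathrm{Id}-P)F_l$ has norm at most $2\mu/\sqrt n$, so it has the required form.

Altogether, $\|R\|_{HS}\le1+\sqrt2+(\sum_l36/s_l)^{1/2}\le3$. ∎

**Proposition 6.** *$X(U)$ has $(P_q)$ for every $2<q<\infty$.*

*Proof.* We may assume that $q$ is even. Let $u:\ell_2^m\to X(U)$ have components $u^L$ in $X_L$ and $u_l$ in $H_l$. The coordinate projections are contractive, so we may assume that only finitely many $L$ occur.

**Step 1: one block.** Put
$$b_l=n_l^{-1/2}\|u_l\|_{S_1},\qquad b(L)=\max_\pm\Big\|\sum_{l\in I_L}\pm b_lf_l\Big\|_U.$$
Choose $F:\ell_2^m\to X_L^*$ with $\sigma(F)\le1$ and $\operatorname{tr}(F^*u^L)=\sigma(u^L)$. Lemma 5 gives
$$\sigma(u^L)\le K\sigma(T_Bu^L)+3\|u^L\|_{HS}+2\sum_{l\in I_L}b_l|vf_l|.$$
The first two terms are at most $C\ell(u^L)$, since $\ell_2(U)$ has cotype 2 and $|x|\le\|x\|$. The last is at most $2\pi_1(v)b(L)\le Cb(L)$, by Lemma 1 applied to $U$.

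Taking the $\ell_2$-sum over $L$, we get
$$\sigma(u)\le C(\ell(u)+b),\qquad b=\Big(\sum_Lb(L)^2\Big)^{1/2}.$$
It remains to prove $b\le C_q\rho_q(u)$.

**Step 2: separating the levels.** By duality there are $w^L\in U^*$ with $\sum_L\|w^L\|^2\le1$, and contractions $V_l:\ell_2^m\to H_l$, such that
$$b=\sum_lw_ln_l^{-1/2}\operatorname{tr}(u_lV_l^*),\qquad w_l=w^L(f_l)\quad(l\in I_L).$$
The signs have been absorbed in the $V_l$, and $|w_l|\le1$.

Let $Q_l$ be the orthogonal projection onto the span of the ranges of the $V_j^*$ with $j<l$. Its rank is at most $2n_{l-1}$. Put $\widetilde V_l=V_l(\mathrm{Id}-Q_l)$. The operators $\widetilde V_l^*$ have mutually orthogonal ranges, so $\widetilde V=(\widetilde V_l)_l$ is a contraction into $\bigoplus_lH_l$.

Replacing $V_l$ by $\widetilde V_l$ changes the sum by at most
$$\sum_l\sqrt{2n_{l-1}/n_l}\,\|u_l\|_{HS}\le\ell(u).$$
Thus
$$b\le\ell(u)+\sum_lw_ln_l^{-1/2}\operatorname{tr}(u_l\widetilde V_l^*). \tag{7}$$

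**Step 3: the adapted vector.** Independently for each $L$, let $\vartheta^L=\pm\theta_i\in H^L$, with a uniformly random sign and index. Write $\vartheta=(\vartheta^L)_L=(\vartheta_l)_l$, and define
$$\psi=(\Sigma_L^{-1}\vartheta^L)_L,\qquad \varphi=\widetilde V^*\psi,\qquad y=(w_ln_l^{-1/2}\vartheta_l)_l.$$
By (4), $y$ lies in the unit ball of $X(U)^*$. Since $\mathbb E\,\psi\otimes\vartheta=\mathrm{Id}$, the sum in (7) equals $\mathbb E\langle u\varphi,y\rangle$. It is therefore at most $\mathbb E\|u\varphi\|$.

We have $\|\langle\vartheta^L,t\rangle\|_{L_q}\le C_q|t|$ uniformly in $L$. This follows from Lemma 2(c) when $2L\ge q$, and only finitely many $L$ remain.

Also $\|\Sigma_L^{-1}\|\le2$, and independent symmetric variables satisfy
$$\Big\|\sum\xi_L\Big\|_{L_q}\le\sqrt q\Big(\sum\|\xi_L\|_{L_q}^2\Big)^{1/2}.$$
Hence $\varphi/C'_q$ is a $q$-vector for a constant $C'_q$ independent of $u$. So (7) gives $b\le C_q\rho_q(u)$. ∎

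**Proof of Theorem A.** Take $X=X(U)$ with a Babenko basis. It has type 2 by Proposition 4. It satisfies (M1)–(M3) by Proposition 6 and Lemma 1. Finally, $C_2(X_L)\ge cL^a\to\infty$ by Proposition 3. ∎

## 5. Embedding in a GT space

**Theorem 7.** *Every separable space with $(P_4)$ embeds isometrically in a separable space $Z$ such that $Z$ and $Z^*$ are GT spaces.*

Applied to either choice of $X(U)$, this proves Theorem B. We follow [P1], with $(P_4)$ in place of cotype 2.

Let $\Lambda_d=L_1(\{-1,1\}^d)$, and let $R_d$ be the span of the coordinate functions. On $R_d$ we have $\|\cdot\|_1\le\|\cdot\|_2\le\sqrt2\|\cdot\|_1$. The following lifting lemma goes back to Kisliakov and Pisier; see [P2, Chapter 6].

**Lemma 8.** *There is a universal $K_0\ge1$ such that, for $b_1,\dots,b_m\in\Lambda_d$, there are $r_k\in R_d$ with*
$$\Big\|\Big(\sum_k(b_k+r_k)^2\Big)^{1/2}\Big\|_1\le K_0\,\mathbb E\operatorname{dist}\Big(\sum_k\varepsilon_kb_k,R_d\Big).$$

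*Proof.* Choose $r(\varepsilon)\in R_d$ minimizing the norm of $\Phi(\varepsilon)=\sum\varepsilon_kb_k+r(\varepsilon)$. Put $r_k=\mathbb E\,\varepsilon_kr(\varepsilon)$ and $r'=r-\sum\varepsilon_kr_k$.

Let $\mathcal N$ be the averaging operator that multiplies Walsh functions of degree $j$ in $\varepsilon$ by $2^{-j}$. Then $\Phi-2\mathcal N\Phi=r'-2\mathcal Nr'$. Since $|1-2^{1-j}|\ge1/2$ for $j\ne1$, Parseval's identity gives
$$\|r'\|_{L_2(\Lambda_d)}\le6\sqrt2\,\|\Phi\|_{L_2(\Lambda_d)}.$$
So $\sum\varepsilon_k(b_k+r_k)=\Phi-r'$ has norm at most $10\|\Phi\|_{L_2(\Lambda_d)}$. Now apply Khintchine's inequality in $\Lambda_d$ and Kahane's inequality in $\Lambda_d/R_d$. ∎

*Proof of Theorem 7.* We identify a finite sequence $(x_k)$ with the operator $e_k\mapsto x_k$. Put
$$\widetilde\rho(u)=\sup\mathbb E\|u(\varepsilon+\varphi)\|,$$
where $\varphi$ ranges over the 4-vectors independent of $\varepsilon$. Then $\rho_4\le\widetilde\rho\le3\rho_4$. Fix $M\ge2K_0$ such that the given space satisfies
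$$\sigma(u)\le M\widetilde\rho(u)\quad\text{for all }u. \tag{8}$$

**One extension preserves (8).** Suppose that $E$ satisfies (8), and let $A:R_d\to E$ have norm at most $\eta=1/(8K_0)$. Set
$$E'=(\Lambda_d\oplus_1E)/\{(r,-Ar):r\in R_d\}.$$
The map $x\mapsto[0,x]$ is an isometric embedding, and $b\mapsto[b,0]$ is a contraction extending $A$. From $\|Ar\|\le\eta\|b+r\|+\eta\|b\|$ we get
$$\|[b,x]\|\ge\|x\|+(1-\eta)\operatorname{dist}(b,R_d)-\eta\|b\|. \tag{9}$$

Let $z_k=[b_k,x_k]$ and $\Delta=\mathbb E\operatorname{dist}(\sum\varepsilon_kb_k,R_d)$. By Lemma 8, we may choose the representatives so that $\|(\sum b_k^2)^{1/2}\|_1\le K_0\Delta$.

The vector $\chi=\varepsilon+\varphi$ has covariance at most $2\,\mathrm{Id}$, so $\mathbb E\|\sum\chi_kb_k\|\le\sqrt2K_0\Delta$. Jensen's inequality gives $\mathbb E\operatorname{dist}(\sum\chi_kb_k,R_d)\ge\Delta$. By (9), therefore, $\widetilde\rho(z)\ge\widetilde\rho(x)+\Delta/2$.

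Minkowski's inequality gives $\sigma(b)\le K_0\Delta$. Hence
$$\sigma(z)\le\sigma(x)+\sigma(b)\le M\widetilde\rho(x)+K_0\Delta\le M\widetilde\rho(z).$$
So $E'$ satisfies (8) with the same constant.

**Iteration.** Starting from the given space, use this step to build separable spaces $E_0\subset E_1\subset\cdots$. By a diagonal enumeration, we arrange that for every $d$ and $j$, each operator in a countable dense subset of the $\eta$-ball of $\mathcal L(R_d,E_j)$ is eventually extended.

The completion $Z$ of the union satisfies (8) by continuity, so it has $(P_4)$. By successive approximation, every $A:R_d\to Z$ extends to $\Lambda_d$ with norm at most $2\|A\|/\eta$. Consequently, every $u:\ell_2^d\to Z$ factors as
$$u=\widehat u\,\iota,\qquad \iota t=\sum t_k\varepsilon_k\in\Lambda_d,\qquad \|\widehat u\|\le C\|u\|. \tag{10}$$

**$Z$ is a GT space.** Let $v:Z\to\ell_2$. Grothendieck's theorem for $\Lambda_d$ gives
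$$\sigma(vu)\le\pi_2(v\widehat u)\le C\|v\|\|u\|.$$
Thus $v$ is 2-summing. By Lemma 1, it is 1-summing.

**$Z^*$ is a GT space.** By (10), $ue_k=\mathbb E\,\varepsilon_k\Phi(\varepsilon)$ for a $Z$-valued function $\Phi$ bounded by $C\|u\|$. Hence
$$\sum\langle z_k^*,ue_k\rangle\le C\|u\|\,\mathbb E\Big\|\sum\varepsilon_kz_k^*\Big\|.$$
Since $\|u\|\le\sigma(u)$, the space $Z^*$ has cotype 2.

Bessel's inequality gives $|u^*z^*|\le\|\langle z^*,\Phi\rangle\|_{L_2}$, so $\pi_2(u^*)\le C\|u\|$. By local reflexivity, every contraction $Z^*\to\ell_2^d$ is a pointwise limit of adjoints of contractions $\ell_2^d\to Z$. Hence every operator $Z^*\to\ell_2$ is 2-summing. By Lemma 1, it is 1-summing. ∎

## 6. The upper bounds in Theorem C

A space $X$ has *weak cotype 2* if $\sqrt k\,a_k(u)\le C\ell(u)$ for all $k$ and all $u:\ell_2^m\to X$. By [Ju, Theorem 1.1], applied to the complexification, this is equivalent to
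$$\sum_{j=1}^J\|x_j\|\le C\sqrt J\max_\pm\Big\|\sum_{j=1}^J\pm x_j\Big\|\quad\text{for all }J\text{ and }x_j\in X. \tag{11}$$
Such a space does not contain the spaces $\ell_\infty^n$ uniformly. By the Maurey–Pisier theorem, its Gaussian and Rademacher averages are equivalent [DJT].

In this section $X$ has weak cotype 2, and constants may depend on $X$.

For $u:\ell_2^m\to X$, choose an orthogonal projection $P$ of rank less than $k$ with $\|u(\mathrm{Id}-P)\|=a_k(u)$. This gives
$$\sigma(u)\le\sqrt{k-1}\,\|u\|+C\sqrt{m/k}\,\ell(u).$$
Taking $k=\lceil\sqrt m\,\ell(u)/\|u\|\rceil$ and using Cauchy–Schwarz, we obtain
$$\Big(\sum_{i=1}^m\|ue_i\|\Big)^2\le Cm^{3/2}\|u\|\,\mathbb E\|u\varepsilon\|. \tag{12}$$

The next proof iterates (12), in the spirit of the regrouping arguments of [T2, Ju].

**Lemma 9.** *Every $u:\ell_2^d\to X$ satisfies $\pi_2(u)\le C\ell(u)+d^{1/8}\|u\|$.*

*Proof.* We may assume that $\pi_2(u)=1$ and $\|u\|\le d^{-1/8}$. We must show that $\ell(u)\ge c$.

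Pietsch domination gives $S_0\ge0$ with $\operatorname{tr}S_0\le1$ and $\|ut\|^2\le\langle S_0t,t\rangle$. Define $S=\min(S_0,d^{-1/4})$ by functional calculus. Splitting $t$ spectrally at $d^{-1/4}$ gives $\|ut\|\le\sqrt2\,|S^{1/2}t|$. Put $m=\lceil d^{1/8}\rceil$, so that $m^2\|S\|\le4$.

*Claim.* Let $\xi$ be symmetric with covariance at most $\mathrm{Id}$, and let $\alpha=\mathbb E\|u\xi\|>0$. If $\xi_i$ are independent copies of $\xi$, then $\xi'=m^{-1/2}\sum_{i\le m}\xi_i$ satisfies $\mathbb E\|u\xi'\|\ge c\alpha^3$.

To prove this, note that $\alpha\le1$, and put
$$h_i=S^{1/2}\xi_i,\qquad \tau=3/\alpha,\qquad x_i=1_{\{|h_i|\le\tau\}}u\xi_i.$$
Since $\mathbb E|h_i|^2\le1$, we have $\mathbb E\|x_i\|\ge\alpha-\sqrt2/\tau\ge\alpha/2$. The random operator $x:e_i\mapsto x_i$ satisfies
$$\|x\|^2\le2\tau^2+2\Big(\sum_{i\ne j}\langle h_i,h_j\rangle^2\Big)^{1/2}.$$
For $i\ne j$ we have $\mathbb E\langle h_i,h_j\rangle^2\le\|S\|$. Hence $\mathbb E\|x\|\le5/\alpha$.

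Apply (12) to $x$, take square roots and expectations, and use Cauchy–Schwarz. With the contraction principle and the symmetry of the $\xi_i$, this gives
$$m^2\alpha^2/4\le Cm^{3/2}\alpha^{-1}\mathbb E\Big\|\sum\varepsilon_ix_i\Big\|\le Cm^2\alpha^{-1}\mathbb E\|u\xi'\|.$$
The claim follows.

Now choose finitely many $t_k$ with $ut_k\ne0$, $\sum t_k\otimes t_k\le\mathrm{Id}$ and $\sum\|ut_k\|^2\ge1/4$. Let $p$ be the probability vector proportional to $(\|ut_k\|^2)_k$. Let $\xi$ take each of the values $\pm t_k/\sqrt{p_k}$ with probability $p_k/2$. Its covariance is at most $\mathrm{Id}$, and $\|u\xi\|\ge1/2$.

Replace $\xi$ by zero where $|\xi|>2\sqrt d$. We still have $\mathbb E\|u\xi\|\ge3/8$. Apply the claim 16 times. With $k=m^{16}\ge d^2$, we obtain
$$c\le\mathbb E\Big\|u\,k^{-1/2}\sum_{i\le k}\xi_i\Big\|\le C\,\mathbb E\Big\|u\,k^{-1/2}\sum_{i\le k}g_i\xi_i\Big\|\le C\ell(u)\,\mathbb E\|Q\|^{1/2},$$
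where $Q=k^{-1}\sum\xi_i\otimes\xi_i$. Finally,
$$\mathbb E\|Q\|\le1+\mathbb E\|Q-\mathbb EQ\|_{HS}\le1+(16d^2/k)^{1/2}\le5.$$
Hence $\ell(u)\ge c$. ∎

**The bound on $c_n$.** We may assume that $n$ is large. Let $u$ have rank at most $n$ and $\pi_2(u)=1$. Since $\sigma(u)\le\pi_2(u)$, it suffices to show $1\le C\sqrt J\,\ell(u)$, where $J=\lceil\log_2\log_2n\rceil$.

Restricting to $(\ker u)^\perp$, we may assume that the domain has dimension at most $n$. Diagonalize a Pietsch matrix $S_0$ for $u$, with decreasing eigenvalues. Put $m_j=2^{2^j}$, and let $P_j$ project onto the coordinates in $(m_j,m_{j+1}]$.

On the coordinates beyond $m_j$, the norm of $u$ is at most $m_j^{-1/2}$. Lemma 9 therefore gives
$$\pi_2(uP_j)\le C\ell(uP_j)+m_j^{-1/4}.$$
The first $m_3=256$ coordinates contribute at most $16\ell(u)$ to $\pi_2(u)$. Also $\sum_{j\ge3}m_j^{-1/4}<1/2$. Hence
$$1\le C\ell(u)+C\sum_{3\le j<J}\mathbb E\|uP_jg\|. \tag{13}$$

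Put $j_0=\lceil\sqrt J\rceil$. The terms with $j<j_0$ sum to at most $j_0\ell(u)$. By (11), the others sum to at most
$$C\sqrt J\,\mathbb E\max_\pm\Big\|\sum_{j_0\le j<J}\pm uP_jg\Big\|\le C\sqrt J\big(\ell(u)+\sqrt{2J}\,m_{j_0}^{-1/2}\big).$$
Here we used Gaussian concentration for at most $2^J$ functions, each with mean at most $\ell(u)$ and Lipschitz constant at most $m_{j_0}^{-1/2}$. Since $Jm_{j_0}^{-1/2}\to0$, the error can be absorbed in (13). This proves $c_n(X)\le C\sqrt{\log\log n}$.

**The bound on $d_n$.** A space $X$ is weak Hilbert exactly when it is $K$-convex and both $X$ and $X^*$ have weak cotype 2 [P3].

Let $E\subset X$ have dimension at most $n$. Its type 2 constant can be computed using $m\le n^2$ vectors [FLM, Lemma 6.1]. For $u:\ell_2^m\to E$, $K$-convexity gives $F:\ell_2^m\to X^*$ with $\ell(F)\le C$ and
$$\ell(u)\le\sum_k\langle ue_k,Fe_k\rangle\le\sigma(u)\sigma(F)\le Cc_{n^2}(X^*)\sigma(u).$$
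Thus $T_2(E)\le C\sqrt{\log\log n}$. Kwapień's inequality $d(E,\ell_2^{\dim E})\le T_2(E)C_2(E)$ now gives $d_n(X)\le C\log\log n$. ∎

## 7. The lower bounds in Theorem C

Given a large $n$, choose the largest power of two $L$ with $s_{2L}\le n$. Then $\dim H^L\le n$ and $L\ge c\log\log n$. So it suffices to prove lower bounds in terms of $L$.

For part 1, apply Theorem 7 to $X(\ell_1)$. The resulting space contains $X_L$, and $C_2(X_L)\ge c\sqrt L$ by Proposition 3.

For part 2, use a Babenko basis with $2a\ge1-\epsilon$. Let $O=\bigoplus O_l$. The $H_l$-component of an element of $\mathcal T_L$ has the form $\Gamma_lz$ with $\sum_i|z(i)|\le\sqrt{s_l}$. By Lemma 2(a),
$$|\langle Oy,y'\rangle|\le\sum_ls_l^{-1}\le1\qquad(y,y'\in\mathcal T_L). \tag{14}$$
Let $W_L$ be $H^L$ with unit ball $\operatorname{conv}(B_{X_L}\cup O\mathcal T_L)$, and put $W=(\bigoplus_LW_L)_{\ell_2}$. The definition and (14) give
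$$O\mathcal T_L\subset B_{W_L}\subset OB_{X_L^*},\qquad \mathcal T_L\subset B_{W_L^*}\subset B_{X_L^*}. \tag{15}$$

**$W$ is weak Hilbert.** We use Pisier's criterion [P3; P4, Chapter 15]. A space is weak Hilbert if
$$|\det(\langle x_i,y_j\rangle)_{i,j\le m}|^{1/m}$$
is bounded over all $m$, all $x_i$ in its unit ball and all $y_j$ in the dual ball.

It is enough to show $a_k(F^*u)\le C/k$ whenever $u:\ell_2^m\to W$ and $F:\ell_2^m\to W^*$ satisfy $\sigma(u),\sigma(F)\le1$. Indeed, taking $ue_i=x_i/\sqrt m$ and $Fe_j=y_j/\sqrt m$ then bounds the expression above by $Cm/(m!)^{1/m}\le eC$. By continuity, we may assume that only finitely many $L$ occur.

By (15), we can apply Lemma 5, with scaling, to each block of $F$ and of $Ou$. This gives
$$F=T^*F_0+F',\qquad u=O\widetilde T^*u_0+u'.$$
Here $T$ and $\widetilde T$ are direct sums of chain operators, and they take values in a Hilbert space. Also $\|F_0\|_{HS},\|u_0\|_{HS}\le K$.

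Each of $F'$ and $u'$ is a sum of two operators. The first has Hilbert–Schmidt norm at most 3. The second has $H_l$-components of norm at most $2n_l^{-1/2}$.

Discarding the levels with $n_l<k/2$ removes rank less than $k$ from the second operator, and leaves norm at most $C/\sqrt k$. Thus $a_k(F'),a_k(u')\le C/\sqrt k$, and so $a_k(F'^*u')\le C/k$.

The remaining part is
$$F^*u-F'^*u'=F_0^*(Tu)+(\widetilde TOF)^*u_0-F_0^*(TO\widetilde T^*)u_0.$$
By (15), $\|Tu\|_{HS}\le1$ and $\|\widetilde TOF\|_{HS}\le1$. By (14), $\|TO\widetilde T^*\|\le1$. This part therefore has trace norm at most $2K+K^2$. Hence $a_k(F^*u)\le C/k$.

**$W_L$ is far from Euclidean.** Choose $w\in U^*$ of norm one with $\sum_{l\in I_L}w_l=\lambda(L)$, where $w_l=w(f_l)$. Put $y_i=(w_l\gamma_{l,i})_l\in\mathcal T_L$, and let
$$M=\big(N^{-1}\langle Oy_i,y_j\rangle\big)_{i,j\le N}.$$
By (15), $Oy_i\in B_{W_L}$ and $y_j\in B_{W_L^*}$. Any Hilbert norm on $W_L$ expresses $M$ as a product of two Hilbert–Schmidt operators, which gives $\|M\|_{S_1}\le d(W_L,\ell_2^D)$.

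On the other hand, $M=\Theta^*\Delta\Theta$, where $\Theta e_i=\theta_i/\sqrt N$ and $\Delta=\bigoplus_lw_l^2n_l^{-1}O_l$. By Lemma 2(c), $\Theta$ has a right inverse of norm at most $\sqrt2$. Therefore
$$d(W_L,\ell_2^D)\ge\tfrac12\|\Delta\|_{S_1}=\tfrac12\sum_{l\in I_L}w_l^2\ge\frac{\lambda(L)^2}{2L}\ge cL^{2a}.$$
This completes the proof of Theorem C. ∎
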